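# From higher symmetries to recursion operators and Lax pairs for scalar evolution equations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 Does an integrable equation have a Lax pair?

An evolution equation may be called integrable because it has infinitely many symmetries and conservation laws, because it has a recursion operator, or because it has a Lax pair with a spectral parameter. Producing symmetries and conservation laws from the last two structures is classical [Ol]. The opposite implication has been checked one equation at a time.

Sardón's thesis [Sa] approaches it through reciprocal transformations. Its Chapter 5 conjectures that every integrable equation can be brought to a form that passes the Painlevé test, from which a Lax pair could be obtained. Its conclusions ask for a uniform way of deriving Lax pairs.

This paper proves the existence of a Lax pair for scalar evolution equations
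$$u_t=K(x,u,u_1,\dots,u_n),\qquad u_i=\partial_x^iu,\quad n\ge 2.\tag{1.1}$$
If (1.1) has symmetries and canonical conservation laws of arbitrarily high order, then it has a weakly nonlocal recursion operator and a zero-curvature representation with a non-removable spectral parameter. The order $n$ is arbitrary, and $K$ may be fully nonlinear and non-polynomial. No classification or preliminary change of variables is used.

### 1.2 Earlier results

Ibragimov and Shabat showed that higher symmetries yield a *formal* recursion operator, which is an infinite series in $D^{-1}$ [IS, MSS]. In general such a series cannot be applied to a symmetry and defines no spectral problem of finite rank.

True recursion operators have been found case by case from classification results. These cover homogeneous polynomial equations [SW1], and equations of orders 3 and 5 with constant leading coefficient [MS]. The general classification is unfinished even in order 3 [HS]. Bilge and Mizrahi [BM] construct recursion operators for the top-level parts of certain equations of order at most 15, and point out that a finite expression is not guaranteed in general.

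The structure of weakly nonlocal and rational recursion operators is studied in [SW2, Ca]. The method of [HKP] searches for Lax pairs among invariant manifolds of the linearized equation.

The proof below borrows three ideas:

- Resonances of dispersion laws are used as in Zakharov–Schulman [ZS] and [SW1]. Here the waves travel on an arbitrary background.
- The Skolem–Mahler–Lech theorem locates the resonances, as in [BSW].
- An algebraic curve is recovered from the multipliers of a lattice of Laurent series, in the spirit of Ostapenko [Os].

The paper is arranged as follows.

**Section 2: Fundamentals.** Notation, the formal wave function and the main theorem.

**Section 3: Multi-wave solutions.** The interaction of two and three waves.

**Section 4: Resonances.** The interaction terms have simple poles, whose residues form a finite set of waves.

**Section 5: A residue identity.** A matrix of Laurent series that preserves a lattice.

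**Section 6: The recursion operator.** It is found in the centre of the algebra generated by this matrix and its derivatives.

**Section 7: The Lax pair.** Its construction and the non-removability of its parameter.

## 2. Fundamentals

Let $\mathcal F$ be the field of meromorphic functions, on a fixed connected domain, of finitely many of the variables $x,u_0=u,u_1,\dots$. After shrinking the domain, $\rho=(\partial K/\partial u_n)^{-1/n}$ belongs to $\mathcal F$. The derivations
$$D=\partial_x+\sum u_{i+1}\partial_{u_i},\qquad X=\sum D^i(K)\,\partial_{u_i}$$
commute, and $\ker D=\mathbb C$. We write $F_*=\sum(\partial F/\partial u_i)D^i$, and $F^{(j)}$ for the higher Fréchet derivatives. The order of $F$ is that of $F_*$.

Put $\mathcal L=X-K_*$. A *symmetry* is an $S\in\mathcal F$ with $\mathcal LS=0$. A *recursion operator* is a pseudodifferential operator $R$ over $\mathcal F$ with $X(R)=[K_*,R]$. The coefficient of $D^{-1}$ in $A$ is denoted by $\operatorname{res}A$.

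**Theorem 2.1** ([IS, MSS]; see [HS, Theorem 4]). *If (1.1) has symmetries of arbitrarily high order, it has a recursion operator $L=\rho^{-1}D+l_0+l_1D^{-1}+\cdots$.*

Let $E=\mathcal F((k^{-1}))$. Elements of $\mathbb C((k^{-1}))$ are called *constant series*. Every pseudodifferential operator is uniquely a sum $\sum a_jL^j$ with $a_j\in\mathcal F$. Let it act on a symbol $\psi=\psi(k)$ by
$$\Big(\sum a_jL^j\Big)\psi=\Big(\sum a_jk^j\Big)\psi .$$
This identifies the ring of operators with $E\psi$. Set $X(A\psi)=(X(A)+AK_*)\psi$. This map commutes with $D$, and by Theorem 2.1 it commutes with $k$. Therefore
$$D\psi=p\psi,\qquad X\psi=K_*\psi=q\psi,\qquad Xp=Dq,$$
where $p=\sum_{j\ge-1}p_jk^{-j}$, $p_{-1}=\rho$ and $q=k^n+\cdots$.

The $p_j$ are the *canonical densities*, in the form of [CLL, MS]. Put $\gamma_j=\delta p_j/\delta u$ and let $\mathcal C$ be the $\mathbb C$-span of the $\gamma_j$. Then $p_{j*}=\gamma_j+D\circ B_j$ with $B_j$ a differential operator. Every $\gamma\in\mathcal C$ satisfies $\gamma_*^\dagger=\gamma_*$ and $X\gamma=-K_*^\dagger\gamma$. Replacing $L$ by $L+c_0+c_1L^{-1}+\cdots$, with $c_i\in\mathbb C$, reparametrizes $k$ and leaves $\mathcal C$ unchanged.

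**Definition 2.2.** Equation (1.1) is *S-integrable* if both its symmetries and the elements of $\mathcal C$ have unbounded order.

The second condition is our form of the usual requirement of infinitely many nontrivial canonical densities [HS, Definition 7]. It excludes linear equations and the Burgers equation.

**Theorem 2.3.** *Let (1.1) be S-integrable.*

*(a) It has a recursion operator*
$$R=P+\sum_{i=1}^dS_iD^{-1}\gamma^{(i)},\tag{2.1}$$
*where $P$ is a differential operator of order $m\ge1$, the $S_i$ are symmetries, and the $\gamma^{(i)}\in\mathcal C$ are linearly independent. There is a series $\chi(k)=\sum\chi_ik^i\in E$ whose coefficients are symmetries of unbounded order, with $\gamma\chi_i\in D\mathcal F$ for all $\gamma\in\mathcal C$. For a suitable choice of antiderivatives,*
$$R\,\chi(k)=\lambda(k)\,\chi(k),$$
*where $\lambda(k)=k^m+\cdots$ is a constant series.*

*(b) The eigenvalue problem $R\varphi=\lambda\varphi$ is a system $DY=U(\lambda)Y$ of size $m+d$, and*
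$$XU-DV+[U,V]=0$$
*for a matrix $V(\lambda)$. Both matrices have entries in $\mathcal F[\lambda]$. The parameter is non-removable: no matrix $H$ over $\mathcal F(\lambda)$, or even over $E$ with $\lambda=\lambda(k)$, satisfies $\partial_\lambda U=DH-[U,H]$.*

The last condition is the infinitesimal criterion of [Ma]. From now on, (1.1) is S-integrable.

We shall use rank-one modules such as $E\psi(k)\psi(-k)$, on which $D$ and $X$ act by the Leibniz rule. The degree of an element is that of its coefficient. An element is *horizontal* if $D$ and $X$ annihilate it.

**Lemma 2.4.** *(a) If $a\in E$ has leading term $a_jk^j$, then*
$$\mathcal L(a\psi)=\big(-n\rho^{-1}(Da_j)k^{n-1+j}+\text{lower terms}\big)\psi .$$
*In particular, the solutions of $\mathcal L\eta=0$ in $E\psi$ are the multiples of $\psi$ by constant series.*

*(b) Let $\eta\neq0$ solve $\mathcal L\eta=0$ in a rank-one module over $E$ or $E(k^{1/2})$, with $D\eta/\eta=c\rho k+\text{lower terms}$ and $c\in\mathbb C^*$. Then $D\eta/\eta=p(\mu)$ and $X\eta/\eta=q(\mu)$ for a constant series $\mu=ck+\cdots$, possibly in $k^{-1/2}$.*

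*Proof.* Part (a) is the Leibniz rule. For (b), suppose that $D\eta/\eta-p(\mu)$ has leading term $ak^j$ with $j<1$. Then $K_*\eta/\eta-q(\mu)$ has leading term $nc^{n-1}\rho^{-1}ak^{n-1+j}$. The $X$-derivative of the first difference equals the $D$-derivative of the second, so $a/\rho\in\mathbb C$. Replace $\mu$ by $\mu+(a/\rho)k^j$ and repeat. ∎

## 3. Multi-wave solutions

Let $\mathcal R_r$ be the ring of series $\sum_{j\le j_0}F_j$ with $F_j\in\mathcal F\otimes\mathbb C(k_1,\dots,k_r)$ homogeneous of degree $j$. Such a series is *regular* along a hypersurface if none of its components has a pole there. Put
$$\psi_i=\psi(k_i),\qquad G_m=\Big(\sum k_i\Big)^m-\sum k_i^m,\qquad \omega=e^{2\pi i/3}.$$

For $r\ge2$, the operator $\mathcal L$ acts on $\mathcal R_r\psi_1\cdots\psi_r$ as $-G_n$ plus an operator of lower degree. Hence it is invertible. With $\varepsilon_i^2=0$, the equation $X\mathbf u=K(\mathbf u)$ therefore has a unique solution
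$$\mathbf u=u+\sum\varepsilon_i\psi_i+\sum_{i<j}\varepsilon_i\varepsilon_j\Phi_{ij}+\varepsilon_1\varepsilon_2\varepsilon_3\Phi_{123},$$
where $\Phi_{12}=f(k_1,k_2)\psi_1\psi_2$ and $\Phi_{123}=h(k_1,k_2,k_3)\psi_1\psi_2\psi_3$. Explicitly,
$$\mathcal L\Phi_{12}=K^{(2)}(\psi_1,\psi_2),\tag{3.1}$$
$$\mathcal L\Phi_{123}=K^{(2)}(\Phi_{12},\psi_3)+K^{(2)}(\Phi_{13},\psi_2)+K^{(2)}(\Phi_{23},\psi_1)+K^{(3)}(\psi_1,\psi_2,\psi_3).\tag{3.2}$$
The series $f$ and $h$ are symmetric, and $\deg f\le n$. For $F\in\mathcal F$, let $F_I$ be the coefficient of $\prod_{i\in I}\varepsilon_i$ in $F(\mathbf u)$.

### 3.1 Location of the poles

**Lemma 3.1.** *There is a constant $C$ with the following property. Every symmetry $S$ of order $m\ge2$, suitably scaled, has a monic $\Omega_S\in\mathbb C[k]$ of degree $m$ such that $S_*-\Omega_S(L)$ has order at most one and*
$$\deg\Big(S_I-\sum_{i\in I}\Omega_S(k_i)\,\Phi_I\Big)\le C\qquad(|I|=2,3).\tag{3.3}$$

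*Proof.* The series $S(\mathbf u)$ solves the equation linearized at $\mathbf u$. Its $\varepsilon_1$-component gives $\mathcal L(S_*\psi)=K^{(2)}(\psi,S)$, which has degree at most $n$. By Lemma 2.4(a), the coefficients of $k^j$ in $S_*\psi/\psi$ are constant for $j\ge2$. This defines $\Omega_S$.

Now $T=S(\mathbf u)-\sum\Omega_S(k_i)\varepsilon_i\partial\mathbf u/\partial\varepsilon_i$ also solves the linearized equation. The component $T_\emptyset$ has degree zero and each $T_i$ has degree at most one. The remaining components are obtained from these by inverting $\mathcal L$, so their degrees are bounded in terms of $K$ alone. ∎

**Lemma 3.2.** *Apart from $k_i=0$, the poles of $f$ lie on the lines $k_2=\zeta k_1$ with $\zeta\in\{-1,\omega,\omega^2\}$. If such a line is a pole, then $G_m(1,\zeta)=0$ for all sufficiently large orders $m$ of symmetries. The poles of $h$ lie on $k_i=0$, on $k_i+k_j=0$, and on the poles of the $f(k_i,k_j)$.*

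*Proof.* Consider an irreducible hypersurface other than $k_i=0$. In the case of $h$, assume also that it is not a pole of any $f(k_i,k_j)$. Let $j$ be the highest degree in which $f$, respectively $h$, has a pole on it. For $m>C-j$, the component of degree $m+j$ in (3.3) shows that $G_m$ vanishes on the hypersurface.

Thus $(\sum k_i)^m=\sum k_i^m$ at its generic point for infinitely many $m$. By the Skolem–Mahler–Lech theorem [Le], this holds on a full arithmetic progression. By the Vandermonde determinant, each nonzero element of the list $k_1,\dots,k_r,\sum k_i$ is then a root of unity times another element of the list.

For $r=2$, either one of the three vanishes, or $k_2/k_1$ and $1+k_2/k_1$ are both roots of unity. The latter gives $k_2/k_1=\omega^{\pm1}$.

For $r=3$, none of the four vanishes, since $G_m$ is nonzero on the corresponding planes. After renumbering, $k_1=\zeta k_2$ and $\sum k_i=\zeta'k_3$. These two equations hold on a surface only if $\zeta=-1$ and $\zeta'=1$. ∎

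### 3.2 Fast and slow variables

Divide the variables into a fast and a slow group, one of which has a single element. If the components of a series have bounded degree in the fast variables, it can be expanded in descending powers of them. This expansion is injective and commutes with products, $D$ and $X$.

For $F\in\mathcal F$ put $\delta_lF=F_*\psi(l)$. For $k\gg l$ put $\delta_l\psi(k)=\psi(k)D^{-1}\delta_lp(k)$. Then $\delta_l$ is a derivation commuting with $D$ and $X$.

**Lemma 3.3.** *The series $f$ and $h$ have bounded degree in each group of variables, and*
$$\Phi_{12}=\delta_{k_2}\psi_1\qquad(k_1\gg k_2),\tag{3.4}$$
$$\Phi_{123}=\delta_{k_3}\Phi_{12}\qquad(k_1,k_2\gg k_3),\tag{3.5}$$
$$\Phi_{123}=\psi_3\big(D^{-1}p(k_3)_{12}+D^{-1}p(k_3)_1\cdot D^{-1}p(k_3)_2\big)\qquad(k_3\gg k_1,k_2).\tag{3.6}$$

*Proof.* If a single variable $l$ is fast, $\mathcal L$ has degree $n-1$ in $l$. Its leading part is $-n\rho^{-1}l^{n-1}D$, with $D$ acting on the slow factor. If $k_1,k_2$ are fast, its fast degree is $n$ and its leading part is $-G_n(k_1,k_2)$.

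In both cases $G_n$ has the same fast degree as $\mathcal L$. Solving (3.1) and (3.2) component by component therefore keeps the fast degree bounded. The leading parts are injective, so it remains to check that the right-hand sides satisfy (3.1) or (3.2).

For (3.4) and (3.5), apply $\delta$ to $\mathcal L\psi=0$ and to (3.1). For (3.6), set $\varepsilon_3=0$ and consider
$$\psi_3\exp D^{-1}\big(p(k_3)(\mathbf u)-p(k_3)\big).$$
Its logarithmic derivatives are $p(k_3)(\mathbf u)$ and $q(k_3)(\mathbf u)$, so it solves the equation linearized at $\mathbf u$. The right-hand side of (3.6) is its $\varepsilon_1\varepsilon_2$-coefficient. ∎

By Lemma 3.2, the other factors in the denominators of $h$ expand into units along $k_1+k_2=0$. Regularity along this plane can therefore be tested on the coefficients of (3.5) or of (3.6).

## 4. Resonances

### 4.1 The poles are simple

A priori, the order of a pole may grow from one component to the next.

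**Lemma 4.1.** *Let $\zeta\in\{-1,\omega,\omega^2\}$. Put $j=1$ if $\zeta=-1$ and $j=2$ otherwise. There is a monic $\Pi\in\mathbb C((k_1^{-1}))[k_2]$ of degree $j$, with top homogeneous component $(k_2-\zeta k_1)^j$, such that $\Pi f$ is regular along $k_2=\zeta k_1$.*

*Proof.* Let $\bar\Phi$ be the class of $\Phi_{12}$ modulo regular series, and assume it is nonzero. Put $s=k_2/k_1-\zeta$ and $z=1/k_1$. The ring $\mathbb C[[s,z]]$ acts on such classes, because $s$ lowers the pole order of each component and $z$ lowers the degree.

It suffices to find, for every $N$, a Weierstrass polynomial $\Pi_N\in\mathbb C[[z]][s]$ of degree $j$ with $\deg\Pi_N\bar\Phi\le-N$. Indeed, this is an affine condition on finitely many coefficients, and a decreasing sequence of nonempty affine subspaces of this kind has a common point.

By (3.3),
$$\deg\big(\Omega_S(k_1)+\Omega_S(k_2)-S_*\big)\bar\Phi\le C.\tag{4.1}$$

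*Case $\zeta=-1$.* Large orders $m$ are odd by Lemma 3.2. The series $k_1^{-m}(\Omega_S(k_1)+\Omega_S(k_2))$ reduces modulo $z$ to $1+(s-1)^m$. It is therefore a unit times a Weierstrass polynomial of degree one.

The operator $D$ acts as $\rho(k_1+k_2)$ plus an operator of degree at most zero. Hence the part of $S_*$ of degree $i\ge0$ is divisible by $(k_1+k_2)^i$. Only finitely many components of $\bar\Phi$ have degree greater than $-N$, so $\deg k_1^{-m}S_*\bar\Phi\le-N$ for large $m$. Now (4.1) gives $\Pi_N$.

*Case $\zeta=\omega$* (the case $\omega^2$ is identical). Here $D$ is invertible on regular series, so $L$ acts on the classes. The operator $y=L/k_1-1-\omega$ commutes with $s$ and $z$, and $y-s$ lowers the degree. Thus $\mathbb C[[s,y,z]]$ acts.

After enlarging $C$, we may replace $S_*$ by $\Omega_S(L)$ in (4.1). Divided by $k_1^m$, the resulting operator reduces modulo $z$ to
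$$1+(\omega+s)^m-(1+\omega+y)^m .$$
This vanishes at the origin, since $m\equiv\pm1\pmod 6$ for large orders. So the operator is a unit times $y-y_S(s,z)$. Implicit differentiation at the origin gives
$$\partial_sy_S=c,\qquad\partial_s^2y_S=(m-1)\,c\,(\omega^2+\omega c),\qquad c=\omega^{2(m-1)}.$$
Here $\omega^2+\omega c\ne0$ because $c^3=1$.

Choose $S,S'$ of large distinct orders that are congruent modulo 6. Then $y_S-y_{S'}$ has order exactly two in $s$ modulo $z$. Its Weierstrass polynomial is $\Pi_N$. ∎

For $\gamma\in\mathcal C$ define
$$Y_\gamma=D^{-1}(\gamma\Phi_{12}+\psi_1\gamma_*\psi_2).$$
Varying $p_{j*}=\gamma_j+DB_j$ gives
$$D^{-1}(p_j)_{12}=Y_{\gamma_j}+B_j\Phi_{12}+(\delta_{k_2}B_j)\psi_1 .\tag{4.2}$$
If $\gamma$ has order $N>n$, the top component of $Y_\gamma$ is a nonzero multiple of $k_2^N/(k_1+k_2)$.

**Proposition 4.2.** *The parameter $k$ can be chosen so that all poles of $f$, $h$ and $Y_\gamma$, other than $k_i=0$, are simple in every component. The series $f$ has a pole on $k_1+k_2=0$, and one of the following holds.*

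*Type I. It has no other pole off the axes.*

*Type II. It has poles on both lines $k_2=\omega^{\pm1}k_1$. If $g(k)=\operatorname{Res}_{k_2=\omega k}f(k,k_2)$, then $g\psi(k)\psi(\omega k)$ has the same logarithmic derivatives as $\psi(-\omega^2k)$, and*
$$\operatorname{Res}_{k_3=\omega k_1}h=g(k_1)\,f(-\omega^2k_1,k_2).\tag{4.3}$$
*The same holds with $\omega$ and $\omega^2$ exchanged and $g$ replaced by $\bar g(k)=-\omega^2g(\omega^2k)$.*

*Proof.* **Step 1.** By Lemma 4.1 there is a constant series $\iota(k)=-k+\cdots$ such that $(k_2-\iota(k_1))f$ is regular along $k_1+k_2=0$. By (3.5), the same factor makes $h$ regular along that plane. By (3.6) and (4.2), it makes every $Y_\gamma$ regular.

If $f$ itself were regular, the same argument would make $Y_\gamma$ regular. This is false for $\gamma$ of large order. So $f$ has a pole, $\iota$ is unique, and the symmetry of $f$ gives $\iota\circ\iota=\mathrm{id}$.

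**Step 2.** Suppose that $f$ has a pole on $k_2=\omega k_1$. Adjoin $k_1^{1/2}$, and let $\Pi$ be the monic polynomial of least degree that removes this pole. It divides the polynomial of Lemma 4.1, so it has a root $\kappa(k_1)=\omega k_1+\cdots$.

The value $\eta=g\psi(k_1)\psi(\kappa)$ of $\Pi\Phi_{12}$ at $k_2=\kappa$ is nonzero by minimality. By (3.1), $\mathcal L\eta=0$. By Lemma 2.4(b), $\eta$ has the logarithmic derivatives of $\psi(\mu)$ for a constant series $\mu=-\omega^2k_1+\cdots$.

Multiply (3.2) by $\Pi(k_1,k_3)$. The right-hand side becomes regular along $k_3=\omega k_1$, and $G_n$ does not vanish identically there. Hence $\Pi(k_1,k_3)h$ is regular along this plane. At $k_3=\kappa(k_1)$ the right-hand side reduces to $K^{(2)}(\eta,\psi_2)$. Comparison with (3.1) gives
$$\Pi(k_1,k_3)\,h\big|_{k_3=\kappa(k_1)}=g(k_1)\,f(\mu(k_1),k_2).\tag{4.4}$$

The only polar planes of $h$ through the line $(1,-1,\omega)$ are $k_1+k_2=0$ and $k_3=\omega k_1$. By Step 1 and (4.4), the series $(k_2-\iota(k_1))f(\mu(k_1),k_2)$ is therefore regular along $k_2=-k_1$. Since $\omega\cdot(-\omega^2)=-1$, a linear factor removes the pole of $f$ on $k_2=\omega k_1$.

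Thus $\Pi=k_2-\kappa(k_1)$ and $\kappa\circ\mu=\iota$. By uniqueness of $\Pi$, no half-integer powers occur in $\kappa$.

**Step 3.** By symmetry, the pole on $k_2=\omega^2k_1$ is located at $\kappa^{-1}$, and its series $\bar\mu$ satisfies $\bar\mu\kappa=\mu$. Step 2 applied to this pole gives $\kappa^{-1}\bar\mu=\iota$. Hence $\kappa\iota\kappa=\kappa^{-1}\iota$, that is, $\iota\kappa\iota=\kappa^{-2}$. Conjugating once more gives $\kappa^3=\mathrm{id}$, and then $\iota\kappa=\kappa\iota$.

In both types, the substitutions obtained generate a finite group. Averaging over it yields a new parameter $k+\cdots$ in which $\iota=-k$ and, in type II, $\kappa=\omega k$ and $\mu=-\omega^2k$. Formula (4.4) becomes (4.3). The formula for $\bar g$ follows from the symmetry of $f$. ∎

We fix this parameter. Let $\Delta=\{\pm1\}$ in type I, and let $\Delta$ be the group of sixth roots of unity in type II.

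### 4.2 A generating series of symmetries

Put
$$\vartheta(k)=\operatorname{Res}_{k_2=-k}f(k,k_2),\qquad b(k,l)=\operatorname{Res}_{k_2=-k}h(k,k_2,l).$$
Both are even in $k$, and $\deg\vartheta\le n+1$. Off the axes, $b$ has at most simple poles, on the lines $l=\zeta k$ with $\zeta\in\Delta$. By (3.1), the element $\Theta=\vartheta\,\psi(k)\psi(-k)$ satisfies $\mathcal L\Theta=0$.

**Proposition 4.3.** *(a) There is a horizontal element $e=r(k)\psi(k)\psi(-k)$ of degree zero.*

*(b) The coefficients of $\chi=\Theta/e\in E$ are symmetries of unbounded order. The series $b$ has a pole off the axes.*

*(c) For $\gamma\in\mathcal C$, the series $\sigma_\gamma=e^{-1}\operatorname{Res}_{k_2=-k}Y_\gamma$ satisfies $D\sigma_\gamma=\gamma\chi$. If $\gamma$ has order $N>n+1$, then $\sigma_\gamma$ has degree $N$ and a constant leading coefficient. Otherwise it has degree at most $n+1$.*

*(d) For each $N$, the elements of $\mathcal C$ of order at most $N$ form a finite-dimensional space.*

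*Proof.* (a) Let $r_\gamma=\operatorname{Res}_{k_2=-k}Y_\gamma$, which has degree $N$ when $\gamma$ has order $N>n$. By (4.2) and $Xp=Dq$, both $Dr_\gamma$ and $Xr_\gamma$ are differential operators applied to $\Theta$. On $E\psi(k)\psi(-k)$ the operator $D$ does not raise degrees. So these derivatives have degree at most $n+1$.

Thus $k^{-N}r_\gamma$ has degree zero and is horizontal up to degree $n+1-N$. The quotient of two such elements is a constant series to the same accuracy. Let $N\to\infty$ and multiply successively by constant series. The elements then converge to a horizontal $e$.

(b) Since $e$ is horizontal, $\mathcal L\chi=0$. Also $\delta_le=0$, because $D\delta_le=0$ and $D$ is injective on these expanded series. Put $\Phi_\chi(k,l)=(b/r)\,\psi(l)$. Taking residues in (3.5) and (3.6) gives
$$\Phi_\chi=\chi_*\psi(l)\quad(k\gg l),\qquad \Phi_\chi=\sum_j(\sigma_{\gamma_j}+B_j\chi)\,l^{-j}\psi(l)\quad(l\gg k).\tag{4.5}$$
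The second expansion has unbounded degree in $k$, whereas the first does not. So some component of $b/r$ is not a Laurent polynomial. Its expansion for $k\gg l$ contains arbitrarily high powers of $l$. Distinct components contribute distinct monomials, so the $\chi_i$ have unbounded order.

(c) The identity and the degrees follow from the definition of $Y_\gamma$. For $N>n+1$, the leading coefficient is constant because $\deg(\gamma\chi)\le n+1$.

(d) By (c), $\gamma\chi_i$ is a total derivative. Its variational derivative is therefore zero:
$$\sum_{j\le N}\frac{\partial\gamma}{\partial u_j}\,D^j\chi_i+\chi_{i*}^\dagger\gamma=0.$$
Take $N+2$ of the $\chi_i$ with distinct orders and eliminate the $N+1$ partial derivatives of $\gamma$. This gives $\sum c_i\chi_{i*}^\dagger\gamma=0$, where the $c_i\in\mathcal F$ are independent of $\gamma$ and not all zero. The operator is nonzero because the orders are distinct. Its kernel is finite-dimensional. ∎

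**Lemma 4.4.** *The series $b$ has poles on both $l=k$ and $l=-k$. If $\sum_{\zeta\in\Delta}c_\zeta\Phi_\chi(\zeta k,l)$ has no pole off the axes, where the $c_\zeta$ are constant series, then $\sum c_\zeta\chi(\zeta k)=0$.*

*Proof.* By (4.5), any constant linear relation among the $\chi(\zeta k)$ also holds among the $\Phi_\chi(\zeta k,l)$. Moreover, $\chi(-k)$ is a constant multiple of $\chi(k)$, and $b$ is even in $k$. In type I, both claims now follow from Proposition 4.3(b).

In type II, three polar planes of $h$ contain the line $(1,\omega,\omega^2)$. With $s=k_2-\omega k_1$ and $t=k_3-\omega^2k_1$, write
$$h=\frac{H}{s\,t\,(t-\omega s)},$$
where $H$ is regular along that line. By (4.3), the residue of $h$ on each plane has only a simple pole on the line. Hence $H=H_1s+H_2t+\cdots$, and the three iterated residues are
$$H_2=g(k)\vartheta(\omega^2k),\qquad-\omega^2H_1=\bar g(k)\vartheta(\omega k),\qquad\omega^2H_1+H_2=-\omega g(\omega k)\vartheta(k).$$
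Consequently,
$$g(k)\vartheta(\omega^2k)+\omega\,g(\omega k)\vartheta(k)+\omega^2g(\omega^2k)\vartheta(\omega k)=0.\tag{4.6}$$

Substitute $\vartheta=r\chi$. Each of the three resulting coefficients becomes horizontal when multiplied by $\psi(k)\psi(\omega k)\psi(\omega^2k)$. Thus (4.6) is a linear relation among the $\chi(\omega^jk)$ with nonzero constant coefficients. It follows that $\chi(k)$ and $\chi(\omega k)$ span all the $\chi(\zeta k)$, and that (4.6) remains true with $\vartheta(\cdot)$ replaced by $b(\cdot,l)$.

Formula (4.3) and its conjugate give
$$\operatorname{Res}_{l=\omega k}b=g(k)g(-\omega^2k),\qquad\operatorname{Res}_{l=\omega^2k}b=\omega\,g(\omega^2k)g(-k).$$
Their leading terms are $b_0(k)\neq0$ and $\omega b_0(k)$. The residue at $l=\omega^2k$ of the relation for $b$ reads
$$g(k)\operatorname{Res}_{l=\omega^2k}b(\omega^2k,l)=-2\omega^2g(-k)g(\omega k)g(\omega^2k).$$
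So $\operatorname{Res}_{l=k}b$ has leading term $-2\omega^2b_0(k)$, which proves the first claim.

The matrix of residues of $b(k,l)$ and $b(\omega k,l)$ at $l=k$ and $l=\omega k$ has a determinant with leading term
$$(4\omega-\omega)\,b_0(k)\,b_0(\omega k)\neq0 .$$
Hence no nonzero combination of $\Phi_\chi(k,l)$ and $\Phi_\chi(\omega k,l)$ is free of poles. This proves the second claim. ∎

## 5. A residue identity

Call the series $\psi(\zeta k)$ and $\chi(\zeta k)$, for $\zeta\in\Delta$, the *waves*, and denote them by $\Psi_\alpha$. The *frequency* $\nu_\alpha$ is $\zeta$ for $\psi(\zeta k)$ and $0$ for $\chi(\zeta k)$. Let
$$W=\bigoplus_{\zeta\in\Delta}E\psi(\zeta k)\ \oplus\ \bigoplus_{\zeta\in\Delta}E .$$

Let $\mathcal T$ be the space of operators $\xi=P+\sum a_iD^{-1}\gamma^{(i)}$, with $P$ differential, $a_i\in\mathcal F$ and $\gamma^{(i)}\in\mathcal C$. This expression is unique when the $\gamma^{(i)}$ are taken from a fixed basis. The space $\mathcal T$ is stable under left multiplication by $D$ and contains each $D^{-1}p_{j*}$.

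Its elements act on $\psi(\zeta k)$ as pseudodifferential operators. They act on $\chi(\zeta k)$ by the rule $D^{-1}(\gamma\chi)=\sigma_\gamma$. Define
$$v(\xi)=(\xi\Psi_\alpha)_\alpha\in W,\qquad\mathfrak g=v(\mathcal T).$$
Then $\mathfrak g$ is a $D$-stable $\mathcal F$-subspace of $W$.

**Lemma 5.1.** *The elements of $\mathfrak g$ of degree at most $N$ form a finite-dimensional space over $\mathcal F$.*

*Proof.* By Proposition 4.3(c), $\mathcal C$ has a basis adapted to the order filtration in which the orders above $n+1$ are distinct. Write $\xi$ in this basis, and assume $N\ge n+1$.

The terms $D^{-1}\gamma\psi$ have negative degree, so the $\psi(k)$-component of $v(\xi)$ forces $\operatorname{ord}P\le N$. The $\chi(k)$-component then forces every $\gamma^{(i)}$ that occurs to have order at most $N$. Apply Proposition 4.3(d). ∎

Let $\Phi_\alpha(l)$ be $\Phi_{12}(\zeta k,l)$ when $\Psi_\alpha=\psi(\zeta k)$, and $\Phi_\chi(\zeta k,l)$ when $\Psi_\alpha=\chi(\zeta k)$. Every pole of $\Phi_\alpha$ off the axes is simple. Its residue has the form $t_{\alpha\beta}\Psi_\beta$, with $t_{\alpha\beta}$ horizontal and nonzero. The possibilities are:

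| $\Psi_\alpha$ | pole | $\Psi_\beta$ |
|---|---|---|
| $\psi(\zeta k)$ | $l=-\zeta k$ | $\chi(\zeta k)$ |
| $\psi(\zeta k)$, in type II | $l=\omega^{\pm1}\zeta k$ | $\psi(-\omega^{\mp1}\zeta k)$ |
| $\chi(\zeta k)$ | $l=\zeta'k$, if this is a pole | $\psi(\zeta'k)$ |

The first two rows come from Propositions 4.2 and 4.3. In the third, the residue is annihilated by $\mathcal L$, because $\mathcal L\Phi_\chi=K^{(2)}(\chi,\psi(l))$ has no pole off the axes. Lemma 2.4(a) then applies. In every row the pole is at $l=(\nu_\beta-\nu_\alpha)k$.

Put
$$w(l)=\sum_j\operatorname{res}(L^j)\,l^{-j-1}=\rho+\cdots,\qquad\gamma(k)=\sum_j\gamma_jk^{-j}.$$
Define an $E$-linear map $M$ on $W$ as follows. Its diagonal entries are $\gamma(\zeta k)$ for $\psi(\zeta k)$ and $0$ for $\chi(\zeta k)$. For each pole in the table,
$$M_{\alpha\beta}=t_{\alpha\beta}\,\frac{w(l)}{\psi(l)}\bigg|_{l=(\nu_\beta-\nu_\alpha)k}.$$
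All other entries vanish.

**Proposition 5.2.** *$M\mathfrak g\subset\mathfrak g$.*

*Proof.* It suffices to treat $\xi=D^i$ and $\xi=D^{-1}\gamma$. Define, respectively,
$$\Phi_{\alpha,\xi}=D^i\Phi_\alpha,\qquad\Phi_{\alpha,\xi}=D^{-1}\big(\Psi_\alpha\,\gamma_*\psi(l)+\gamma\Phi_\alpha\big).$$
We compute the two expansions and the poles of this series.

*Expansion for $k\gg l$.* By (3.4) and (4.5), $\Phi_{\alpha,\xi}=\delta_l(\xi\Psi_\alpha)$. Hence it equals $A_\alpha\psi(l)$, where $A_\alpha$ is the sum of $(\xi\Psi_\alpha)D^{-1}M_{\alpha\alpha}$ and a series of differential operators. Thus
$$\operatorname{res}A_\alpha=M_{\alpha\alpha}\,\xi\Psi_\alpha .$$

*Expansion for $l\gg k$.* By (3.4), the symmetry of $f$, and (4.5), we have $\Phi_\alpha=\Gamma(\Psi_\alpha)\psi(l)$, where
$$\Gamma(\Psi)=\sum_j(D^{-1}p_{j*}\Psi)\,L^{-j}.$$
Therefore $\Phi_{\alpha,\xi}=\Gamma_\xi(\Psi_\alpha)\psi(l)$, with $\Gamma_\xi(\Psi)$ equal to $D^i\circ\Gamma(\Psi)$ or to $D^{-1}\circ(\Psi\gamma_*+\gamma\Gamma(\Psi))$. Each coefficient of this operator is an element of $\mathcal T$ applied to $\Psi$. In particular,
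$$\operatorname{res}\Gamma_\xi(\Psi_\alpha)=\hat\xi\,\Psi_\alpha$$
for an operator $\hat\xi\in\mathcal T$ that does not depend on $\alpha$.

*Poles.* Off the axes, $\Phi_{\alpha,\xi}$ has only simple poles, with residues $t_{\alpha\beta}\,\xi\Psi_\beta$. This is clear except where $D^{-1}$ is singular, namely for $\Psi_\alpha=\psi(\zeta k)$ and $l=-\zeta k$. There $\Phi_{\alpha,\xi}=Y_\gamma(\zeta k,l)$, and the claim is Proposition 4.2 together with the definition of $\sigma_\gamma$.

For any operator $A=\sum a_jL^j$, the coefficient of $l^{-1}$ in $w(l)A\psi(l)/\psi(l)$ is $\operatorname{res}A$. Apply the residue theorem in $l$ to each homogeneous component of $w(l)\Phi_{\alpha,\xi}/\psi(l)$. It gives
$$\hat\xi\,\Psi_\alpha-M_{\alpha\alpha}\,\xi\Psi_\alpha=\sum_{\beta\ne\alpha}M_{\alpha\beta}\,\xi\Psi_\beta .$$
This says that $Mv(\xi)=v(\hat\xi)$. ∎## 6. The recursion operator

Write $\nabla A=[D,A]$ for $A\in\operatorname{End}_EW$. Let $\mathcal A$ be the unital $\mathcal F$-algebra generated by the $\nabla^jM$, $j\ge0$. It is stable under $\nabla$, and it preserves $\mathfrak g$ by Proposition 5.2.

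For each $\zeta\in\Delta$, let $t_\zeta$ be the vector in the $\chi$-part of $W$ with entries $t_{\alpha\beta}$, where $\Psi_\beta=\psi(\zeta k)$. An entry is zero when there is no pole. These entries are constant series. Let $W_1$ be the $E$-span of the $t_\zeta$ and of the $\psi$-part of $W$.

**Lemma 6.1.** *The space $W_1$ is stable under $D$ and $\mathcal A$, and contains $v(1)$. The restriction $\mathcal A_1$ of $\mathcal A$ to $W_1$ spans $\operatorname{End}_EW_1$ over $E$.*

*Proof.* The space $W_1$ is $D$-stable, and $MW\subset W_1$. This gives the first claim. By Lemma 4.4, every constant covector on the $\chi$-part that annihilates all the $t_\zeta$ also annihilates $(\chi(\zeta k))_\zeta$. Hence $v(1)\in W_1$.

Decompose $\operatorname{End}_EW$ according to the frequency difference $\nu=\nu_\alpha-\nu_\beta$. On the summand with difference $\nu$, and on all its subquotients, $(\rho k)^{-1}\nabla-\nu$ is topologically nilpotent. Different summands therefore have no common composition factor as differential modules. So the $\nabla$-stable space $E\mathcal A$ contains each graded part $M_\nu$ of $M$.

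For $\zeta\in\Delta$, the only possible entry of $M_\zeta^2$ goes from $\psi(-\zeta k)$ to $\psi(\zeta k)$. It is the product of the entries of $M$ from $\psi(-\zeta k)$ to $\chi(\zeta k)$ and from $\chi(\zeta k)$ to $\psi(\zeta k)$. These are nonzero by Lemma 4.4 and Proposition 4.2. Thus $M_\zeta^2M_{-\zeta}^2$ is a nonzero multiple of the projection onto $E\psi(\zeta k)$.

A nonzero $E\mathcal A$-submodule of $W_1$ contains a vector with a nonzero $\psi$-component, because $M$ maps the $\chi$-part injectively into the $\psi$-part. It therefore contains one of the summands $E\psi(\zeta k)$. These summands generate one another: through $M_{\pm1}^2$ in type I, and through the second row of the table in type II. Their images under $M$ then supply the vectors $t_\zeta$.

So $W_1$ is irreducible. An irreducible matrix algebra that contains an operator of rank one is the full matrix algebra. ∎

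*Proof of Theorem 2.3(a).* By Lemma 6.1, $\mathcal A_1$ is a prime ring satisfying a polynomial identity, and its centre is $Z=\mathcal A_1\cap E$. We use Posner's theorem in Rowen's form [Ro]: the localization of such a ring at its nonzero central elements is finite-dimensional over the fraction field of the centre.

If $Z=\mathcal F$, then $\mathcal A_1$ would be finite-dimensional over $\mathcal F$. This is impossible, since the restrictions of the $\nabla^jM$ have unbounded degree. Hence $Z\ne\mathcal F$.

The algebra $Z$ is stable under $D$, and $z\mapsto z\,v(1)$ embeds it in $\mathfrak g$. By Lemma 5.1, its elements of degree at most $N$ form a finite-dimensional $D$-stable subspace of $E$.

Take a reduced echelon basis of this subspace with respect to the powers of $k$. The derivative of a basis element lies in the subspace and has all its pivot coefficients equal to zero. So it vanishes. Thus $Z$ is spanned over $\mathcal F$ by the algebra of constant series
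$$\mathcal O=Z\cap\mathbb C((k^{-1})),$$
and $\mathcal O\neq\mathbb C$.

The algebra $\mathcal O$ has no nonzero element of negative degree, because the powers of such an element would contradict Lemma 5.1. It therefore contains some $\lambda(k)=k^m+\cdots$ with $m\ge1$.

Now $\lambda\,v(1)=v(R)$ for some $R\in\mathcal T$. The $\psi(k)$-component of this identity says that $R=\lambda(L)$. So $R$ is a recursion operator of order $m$ and has the form (2.1). The $\chi(k)$-component says that $R\chi=\lambda\chi$. The remaining properties of $\chi$ are in Proposition 4.3.

Finally, since $X\gamma^{(i)}=-K_*^\dagger\gamma^{(i)}$, the part of $X(R)-[K_*,R]$ of negative order is $\sum(\mathcal LS_i)D^{-1}\gamma^{(i)}$. The $\gamma^{(i)}$ are linearly independent, so the $S_i$ are symmetries. ∎

**Note.** The algebra $\mathcal O$ is a finite module over $\mathbb C[\lambda]$, since it has at most one dimension in each nonnegative degree and none in negative degrees. It is thus the coordinate ring of an affine curve. Every element of $\mathcal O$ gives a weakly nonlocal recursion operator.

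**Example.** For the Korteweg–de Vries equation $u_t=u_3+6uu_1$, the weakly nonlocal recursion operators are the polynomials in $D^2+4u+2u_1D^{-1}$. For the Krichever–Novikov equation, there are such operators of orders 4 and 6, related by the equation of an elliptic curve [DS, HS]. This is why the theorem does not prescribe the order of $R$.

## 7. The Lax pair

*Proof of Theorem 2.3(b).* Let $\mathcal N$ be the $\mathcal F$-span of the operators $D^j$, $j\ge0$, and $D^{-1}\gamma^{(i)}$, $1\le i\le d$. It is stable under the two commuting maps
$$A\mapsto DA,\qquad A\mapsto X(A)+AK_*.$$
The second sends $R-\lambda$ to $K_*(R-\lambda)$, where $\lambda$ is now an indeterminate. Both maps therefore descend to the quotient of $\mathcal N[\lambda]$ by the left multiples of $R-\lambda$ by differential operators.

This quotient is free over $\mathcal F[\lambda]$, with basis $1,D,\dots,D^{m-1}$ and $D^{-1}\gamma^{(1)},\dots,D^{-1}\gamma^{(d)}$. In this basis the two maps have matrices $U$ and $V$. Their commutation is the equation $XU-DV+[U,V]=0$. The system $DY=UY$ reads
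$$P\varphi+\sum S_iy_i=\lambda\varphi,\qquad Dy_i=\gamma^{(i)}\varphi,\qquad Y=(\varphi,\dots,D^{m-1}\varphi,y_1,\dots,y_d).$$

Now put $\lambda=\lambda(k)$. Taking $\varphi=\psi(k)$ gives a solution $Y=\mathbf y\psi$, with $\mathbf y\in E^{m+d}$ and
$$(D+p-U)\mathbf y=0 .$$
Suppose that $\partial_\lambda U=DH-[U,H]$ for a matrix $H$ over $E$. Differentiating the last display in $k$ shows that $\mathbf z=\lambda'(k)H\mathbf y-\partial_k\mathbf y$ satisfies
$$(D+p-U)\mathbf z=(\partial_kp)\,\mathbf y.\tag{7.1}$$

Rescale the component $D^j\varphi$ by $k^{-j}$. Then $U=kU_0+O(1)$, where the eigenvalues of $U_0$ are $0$ and the numbers $\zeta\rho$ with $\zeta^m=1$. The eigenvalue $\rho$ is simple, and its eigenvector is the leading term of $\mathbf y$. Hence $D+p-U$ is injective on $E^{m+d}/E\mathbf y$.

By (7.1), $\mathbf z=z\mathbf y$ for some $z\in E$ with $Dz=\partial_kp$. Thus $p_j$ is a total derivative for every $j\ne0$. This contradicts Definition 2.2. ∎

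## 8. Conclusions and outlook

- For scalar evolution equations, symmetries and canonical conservation laws of unbounded order imply a weakly nonlocal recursion operator and a Lax pair with a non-removable spectral parameter. The recursion operator generates an infinite sequence of local symmetries.

- This establishes, for that class, the existence of the Lax pair that the conjecture in [Sa, Chapter 5] was meant to provide. The construction starts from the linearized equation and is the same for every equation, so no reciprocal transformation has to be found first. We do not prove the Painlevé part of that conjecture.

- Two cases are not covered: equations whose canonical densities have bounded order, and systems. For systems, the step that would need a new argument is the finiteness of the set of waves connected by resonances.
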